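\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\bU}{\mathbf U}

\begin{document}
\title[Sharp Sobolev inequalities for vector fields]{Sharp Sobolev inequalities for vector fields: Cauchy--Riemann, Dirac, Divergence-Free and Curl-Free Cases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the best constant and all the optimizers of the Sobolev inequality for the Cauchy--Riemann operator for every $1<p<2$, and we prove its quadratic stability. This gives the exact norm of the Cauchy transform from $L^p(\C)$ to $L^{2p/(2-p)}(\C)$. We also solve the problem of Frank and Loss on the conformally invariant Sobolev inequality for the Dirac operator on $\R^3$: the best constant is $(18\pi)^{1/3}$, and the optimizers are the conformal images of $(1+|x|^3)^{-1}\eta$ with $\eta$ a constant spinor. As consequences, we obtain sharp Sobolev inequalities for divergence-free fields on $\R^2$ and for curl-free fields on $\R^3$. The proofs rest on divergence identities that couple an optimizer with its dual.
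\end{abstract}
\maketitle

\section{Introduction}

Three questions are usually asked about a functional inequality: what is its best constant, which functions attain it, and does the deficit control the distance to these functions? For the Sobolev inequality
\begin{equation}\label{AT}
\|\nabla u\|_p\geq S_{N,p}\|u\|_q,\qquad 1<p<N,\quad q=\frac{Np}{N-p},
\end{equation}
Aubin \cite{Aub} and Talenti \cite{Tal} answered the first two. For $p=2$, the third was raised by Brezis and Lieb \cite{BL85} and answered by Bianchi and Egnell \cite{BE}.

Having hydrodynamics in mind, Maz'ya \cite[Section 3.9]{M} asked how the best constant of the Heisenberg Uncertainty Principle (HUP) changes for divergence-free vector fields. The answer was found by Cazacu, Flynn and Lam \cite{CFL} for $N=2$ and by Hamamoto \cite{Ham} for $N\geq3$. Curl-free fields were also treated in \cite{CFL}. After a first stability estimate by Duong and Nguyen \cite{DN}, Do, Lam and Lu \cite{DLL} obtained the sharp one, whose constant was evaluated in \cite{HY}.

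\begin{theorema}\label{A}
For curl-free fields $\bU$ on $\R^N$, $N\ge2$,
\[
\|\nabla\bU\|_2\,\||x|\bU\|_2-\frac{N+2}2\|\bU\|_2^2\geq\frac{\sqrt{N^2+4N-4}-N}{2}\inf_{\alpha\in\R,\,\beta>0}\|\bU-\alpha e^{-\beta|x|^2}x\|_2^2 .
\]
\end{theorema}

Sharp stability is now also known for divergence-free fields \cite{DDLLN1,DDLLN2} and for higher and fractional orders \cite{DLLN}; see also \cite{HLZ}. These results involve only $L^2$ norms, so spherical harmonics and the Fourier transform reduce them to one-dimensional problems.

The stronger form of the uncertainty principle, the one used for the stability of matter \cite{LS}, is the Sobolev inequality. For vector fields it reads
\begin{equation}\label{DC}
\big\|(|\dv\bU|^2+|\curl\bU|^2)^{1/2}\big\|_p\geq C\|\bU\|_q ,
\end{equation}
and it is a special case of the Sobolev inequality for the Dirac operator. Here the spherical modes interact. Rearrangement is of limited use as well, because the kernel of the inverse operator is not positive. For curl-free fields, Talenti's comparison theorem \cite{Tal2} applies only when $q\leq2$, a range that is empty in the plane.

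In their work on zero modes, Frank and Loss \cite{FL1} asked for the best constants in two conformally invariant inequalities on $\R^3$. One concerns the curl modulo gauge transformations and is the subject of \cite{WZ2,WZ3}. The other is
\begin{equation}\label{FL}
\|\boldsymbol\sigma\cdot\nabla\psi\|_{3/2}\geq C\|\psi\|_3,\qquad\psi:\R^3\to\C^2,
\end{equation}
where $\boldsymbol\sigma$ denotes the Pauli matrices. Optimizers exist \cite{FL2}. The natural candidates, which come from the Killing spinors of $\mathbb S^3$, give the value $\frac32(2\pi^2)^{1/3}\approx4.054$, but Wang and Zhang \cite{WZ1} showed that they are not optimizers. To our knowledge, the best constant has remained unknown, both in \eqref{FL} and in its planar analogue.

The purpose of this article is to solve these two problems. We begin with the plane, where $D=\partial_1+i\partial_2=2\bar\partial$. For $1<p<2$ let
\[
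q=\frac{2p}{2-p},\qquad a=\max\{q,p'\},\qquad b=\min\{q,p'\},
\]
so that $\frac1a+\frac1b=\frac12$ and $2<b\leq4\leq a$. Put
\[
C_p=\pi\Big(\frac2a\Big)^{1-\frac1a}\Big(\frac2b\Big)^{1-\frac1b}\Big(\frac{2b}{\sin(2\pi/b)}\Big)^{\frac12}.
\]
Let $E_p$ be the set of complex multiples of the functions
\[
\begin{cases}
\overline{(z-z_0)}\,(1+\lambda|z-z_0|^q)^{-2/q}&\text{if }p<4/3,\\
\overline{\Psi}\,(|\Phi|^4+|\Psi|^4)^{-1/2}&\text{if }p=4/3,\\
(1+\lambda|z-z_0|^{p'})^{-2/q}&\text{if }p>4/3,
\end{cases}
\]
where $z_0\in\C$, $\lambda>0$, and $\Phi,\Psi$ are linearly independent polynomials in $z$ of degree at most one.

\begin{theorem}\label{T1}
Let $1<p<2$. For all $u\in L^q(\C;\C)$ with $Du\in L^p$, we have
\[
\|Du\|_p\geq C_p\|u\|_q ,
\]
with equality if and only if $u\in E_p$.
\end{theorem}

Equivalently, the Cauchy transform $F\mapsto\frac1{\pi z}*F$ has norm $2/C_p$ from $L^p$ to $L^q$. From $L^{4/3}$ to $L^4$ its norm is $2/\pi$. When $p\geq4/3$ we have $C_p=S_{2,p}$, so \eqref{AT} remains true, with the same constant, if $\nabla$ is replaced by $2\bar\partial$. When $p<4/3$ the optimizers are vortices. In all cases the inequality is stable.

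\begin{theorem}\label{T2}
For every $1<p<2$ there is $c_p>0$ such that, for all $u$ as above,
\[
\|Du\|_p^2-C_p^2\|u\|_q^2\geq c_p\inf_{u^*\in E_p}\|D(u-u^*)\|_p^2 .
\]
\end{theorem}

In dimension three, let $\mathbb V$ be a finite-dimensional real Euclidean space with skew-symmetric maps $e_1,e_2,e_3$ satisfying $e_ie_j+e_je_i=-2\delta_{ij}$. We write $x\eta=\sum x_je_j\eta$ for $x\in\R^3$, $\eta\in\mathbb V$, and $D=\sum e_j\partial_j$. Inequality \eqref{FL} corresponds to $\mathbb V=\C^2$ and $e_j=-i\boldsymbol\sigma_j$.

\begin{theorem}\label{T3}
For all $\psi\in L^3(\R^3;\mathbb V)$ with $D\psi\in L^{3/2}$, we have
\[
\|D\psi\|_{3/2}\geq(18\pi)^{1/3}\|\psi\|_3 .
\]
Equality holds if and only if $\psi$ is one of
\begin{equation}\label{opt}
\frac{\eta}{1+\lambda|x-x_0|^3},\qquad\frac{(x-x_0)\eta}{1+\lambda|x-x_0|^3},\qquad\frac{(x-x_0)\eta}{|x-x_1|^3+\lambda|x-x_0|^3},
\end{equation}
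with $\eta\in\mathbb V$, $\lambda>0$ and $x_0\neq x_1$.
\end{theorem}

The constant $(18\pi)^{1/3}\approx3.838$ is again the scalar one, $S_{3,3/2}$.

We now explain the method. An optimizer and its dual function solve a first order system. A suitable quotient of powers of their moduli is scale invariant, and we use it as a substitute for the radial variable. Each of the two functions carries a current whose divergence is given by the Bochner formula. We combine the two currents with weights that depend on the quotient, and arrive at an identity in which the excess energy dominates a sum of squares. In the plane the lower bound then comes from the flux at infinity, and in $\R^3$ from the $L^2$ Sobolev inequality for an auxiliary scalar function.

Divergence identities have been used to prove rigidity since Obata \cite{Ob}. For a single spinor, the combination of the Bochner formula, a refined Kato inequality and the Sobolev inequality goes back to Hijazi \cite{Hij} and was used for zero modes by Frank and Loss \cite{FL3}. The point here is to couple two such formulas.

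As consequences, we obtain nonlinear counterparts of the results of \cite{CFL,DLL}. Let
\[
E^{\rm sol}_p=\big\{\alpha(x-x_0)^\perp(1+\lambda|x-x_0|^q)^{-2/q}:\ \alpha\in\R,\ \lambda>0,\ x_0\in\R^2\big\}.
\]

\begin{theorem}\label{T4}
Let $1<p\leq4/3$. There is $c'_p>0$ such that every divergence-free field $\bU\in L^q(\R^2;\R^2)$ with $\curl\bU\in L^p$ satisfies
\[
\|\curl\bU\|_p^2-C_p^2\|\bU\|_q^2\geq c'_p\inf_{\bU^*\in E_p^{\rm sol}}\|\curl(\bU-\bU^*)\|_p^2 .
\]
The left side vanishes exactly on $E_p^{\rm sol}$. In particular, $\|\bU\|_4\leq\frac1\pi\|\curl\bU\|_{4/3}$, and $\frac1\pi$ is sharp.
\end{theorem}

\begin{theorem}\label{T5}
For $N=3$ and $p=3/2$, the best constant in \eqref{DC} is $(18\pi)^{1/3}$. In particular, if $\nabla u\in L^3(\R^3)$, then
\[
\|\Delta u\|_{3/2}\geq(18\pi)^{1/3}\|\nabla u\|_3 ,
\]
with equality if and only if $\nabla u=\alpha(x-x_0)(1+\lambda|x-x_0|^3)^{-1}$ for some $\alpha\in\R$, $\lambda>0$, $x_0\in\R^3$.
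\end{theorem}

Unlike the constant in Theorem \ref{A}, the constants $c_p$ and $c_p'$ come from compactness and are not explicit. We do not treat $N\geq4$, other exponents for $N=3$, or the best constant for planar divergence-free fields when $p>4/3$.

The paper is organized as follows. Section 2 contains the basic properties of optimizers and the reduction of Theorems \ref{T4} and \ref{T5} to the main results. The planar results are proved in Section 3, and Theorem \ref{T3} in Section 4.

\section{Preliminaries and some useful results}

\subsection{Optimizers and their duals}

In this section either $N=2$ and $1<p<2$, or $N=3$, $p=3/2$ and $a=b=3$. The inverse $\cT$ of $D$ is the convolution with a kernel that is homogeneous of degree $1-N$. If $u\in L^q$ and $Du\in L^p$, then $u=\cT Du$ by Liouville's theorem, and $\|\nabla u\|_p\leq C\|Du\|_p$ by the Calder\'on--Zygmund inequality. The first lemma follows the method of Lieb \cite{Lieb}; compare \cite{FL2}.

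\begin{lemma}\label{L1}
Let $\|Du_n\|_p=1$ and $\|u_n\|_q\to\|\cT\|_{L^p\to L^q}$. After translations and norm-preserving dilations, a subsequence converges in $\dot W^{1,p}$ to an optimizer.
\end{lemma}

\begin{proof}
A bounded sequence in $\dot W^{1,p}$ that does not tend to zero in $L^q$ has, after translations and dilations, a subsequence with a nonzero weak limit \cite{Sol}. So we may assume that $u_n\to u\neq0$ weakly and a.e. Let $F_n=Du_n$ and $H_n=\|\cT\|^{-q}\cT^*(|u_n|^{q-2}u_n)$. Then $\|H_n\|_{p'}\leq1$ and $\int\langle H_n,F_n\rangle\to1$. By uniform convexity, $H_n-|F_n|^{p-2}F_n\to0$ in $L^{p'}$. Since $H_n$ is bounded in $\dot W^{1,q'}$, a subsequence of $F_n$ converges a.e., necessarily to $Du$. The Brezis--Lieb lemma, applied to $F_n$ and $u_n$, gives $1\leq\theta^{q/p}+(1-\theta)^{q/p}$ with $\theta=\|Du\|_p^p>0$. Hence $\theta=1$, and the convergence is strong.
\end{proof}

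The Euler--Lagrange equation of a nonzero optimizer $u$ is a system for $u$ and $|Du|^{p-2}Du$. Since $(a-1)(b-1)\neq1$, its two coefficients can be normalized by multiplying the unknowns by real constants. For $N=2$, after conjugating the second function, we get
\begin{equation}\label{S2}
Df=-\frac{2b}a|g|^{b-2}\bar g,\qquad Dg=2|f|^{a-2}\bar f,\qquad(f,g)\in L^a\times L^b .
\end{equation}
Here $u$ is a multiple of $f$ if $p>4/3$, and of $g$ if $p\leq4/3$. For $N=3$ we get
\begin{equation}\label{S3}
D\psi=-3|\chi|\chi,\qquad D\chi=-3|\psi|\psi,\qquad(\psi,\chi)\in L^3\times L^3,
\end{equation}
and $u$ is a multiple of $\psi$.

Let $\Theta=(\psi,\chi)$ stand for a nonzero solution of either system. Throughout the paper,
\[
A=|\psi|,\quad B=|\chi|,\quad\rho=A^a+B^b,\quad E=\int\rho\,dx,\quad O=\{\rho>0\},\quad\Omega=\{AB>0\}.
\]

\begin{lemma}\label{L2}
The pair $\Theta$ is $C^1$, tends to zero at infinity, and $\nabla\Theta\in L^2$. The set $O\setminus\Omega$ has measure zero. If $N=2$, then $\int\rho^\gamma<\infty$ for all $\gamma>2/b$.
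\end{lemma}

\begin{proof}
We use the standard regularity lifting. For $|\ep|<1/a$ let $\mathcal B_\ep=L^{a_\ep}\times L^{b_\ep}$, where $\frac1{a_\ep}=\frac1a+\ep$ and $\frac1{b_\ep}=\frac1b+\ep$. Write the system as $\Theta=\cT\mathcal V\Theta$, with an off-diagonal real-linear $\mathcal V$ whose entries have size $B^{b-2}$ and $A^{a-2}$. Let $\mathcal V_1$ be the restriction of $\mathcal V$ to $\{|x|+|\Theta|>n\}$. By the H\"older and Hardy--Littlewood--Sobolev inequalities, $\cT\mathcal V_1$ is a contraction on both $\mathcal B_0$ and $\mathcal B_\ep$ when $n$ is large. Also $\cT(\mathcal V-\mathcal V_1)\Theta=O((1+|x|)^{1-N})$ lies in both spaces. The Neumann series gives $\Theta\in\mathcal B_\ep$.

Letting $\ep\uparrow1/a$ proves the last assertion, since $b\leq4$. Letting $\ep\downarrow-1/a$ gives $\nabla\chi\in L^r$ for $a'\leq r<\infty$. So $\chi$ is uniformly H\"older continuous and tends to zero. Then $\nabla\psi\in L^r$ for $b'\leq r<\infty$, with the same conclusion for $\psi$. Schauder estimates give $\Theta\in C^1$. Finally, $\nabla\psi=0$ a.e. on $\{A=0\}$, so $B=0$ a.e. there, and vice versa.
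\end{proof}

\subsection{Integration by parts}

\begin{lemma}\label{L3}
Let $\mathcal Y(\psi,\chi)$ be an $\R^N$-valued function with $|\mathcal Y|\leq CAB$. Suppose that it is $C^1$ where $AB>0$, with $|\partial_\psi\mathcal Y|\leq CB$ and $|\partial_\chi\mathcal Y|\leq CA$. Then $\int_\Omega\dv\mathcal Y(\Theta)=0$.
\end{lemma}

\begin{proof}
The field $\mathcal Y(\Theta)$ is locally Lipschitz, vanishes outside $\Omega$, and lies in $L^{N/(N-1)}$. Its gradient is bounded by $C(B|\nabla\psi|+A|\nabla\chi|)\in L^1$. Test with cutoffs $\eta(x/n)$, whose gradients are bounded in $L^N$, and let $n\to\infty$.
\end{proof}

We identify $\R^2$ with $\C$. For a $C^1$ function $\phi$, define
\[
\cJ_\phi=\tfrac12\nabla|\phi|^2-\bar\phi D\phi\quad(N=2),\qquad(\cJ_\phi)_j=\tfrac12\partial_j|\phi|^2-\langle e_j\phi,D\phi\rangle\quad(N=3).
\]
The Bochner formula
\begin{equation}\label{Boch}
\dv\cJ_\phi=|\nabla\phi|^2-|D\phi|^2
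\end{equation}
is a direct computation for smooth $\phi$. By mollification it holds in distributions for $\phi\in C^1$.

\begin{lemma}\label{L4}
Let $N=3$ and $M=|\Theta|$. Then $\int_O|\nabla\Theta|^2/M<\infty$. If $F$ is locally Lipschitz on $[0,\infty)^2\setminus\{0\}$ and homogeneous of degree $-1$, then
\[
\int_\Omega\dv\big(F(A,B)\cJ_\psi\big)=\int_\Omega\dv\big(F(A,B)\cJ_\chi\big)=0 .
\]
\end{lemma}

\begin{proof}
For a unit vector $\nu$ we have $|\nabla\Theta|^2\geq|\partial_\nu\Theta|^2+\frac12|D\Theta-\nu\partial_\nu\Theta|^2$. Taking $\nu$ parallel to $\nabla M$ gives $|\nabla\Theta|^2\geq\frac54|\nabla M|^2-\frac12|D\Theta|^2$. As $\cJ_\Theta\in L^1$ and $\nabla\Theta\in L^2$, we may test \eqref{Boch} for $\Theta$ with $(M+\delta)^{-1}$. This gives
\[
\int\frac{|\nabla\Theta|^2}{M+\delta}\leq\int\frac{|D\Theta|^2+|\nabla M|^2+|\nabla M||D\Theta|}{M+\delta}\leq\frac9{10}\int\frac{|\nabla\Theta|^2}{M+\delta}+C\int M^3 .
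\]
The first claim follows as $\delta\to0$. For the second, the divergences are bounded by $C|\nabla\Theta|^2/M$. Multiply the fields by $\min\{1,(M/\delta-1)_+\}$, which has compact support in $O$. The resulting error is at most $C\int_{\{\delta<M<2\delta\}}|\nabla\Theta|^2/M$, which tends to zero.
\end{proof}

\subsection{The model solutions}

Let $N=2$. From \eqref{S2}, $D(fg)=2A^a-\frac{2b}aB^b$. By Lemma \ref{L3}, $\int A^a=2E/a$ and $\int B^b=2E/b$. Hence
\begin{equation}\label{Q2}
\frac{\|Df\|_{b'}}{\|f\|_a}=\frac{\|Dg\|_{a'}}{\|g\|_b}=C_p\sqrt{\frac E{E_0}},\qquad E_0=\frac{2\pi m}b,\quad m=\frac\pi{\sin(2\pi/b)} .
\end{equation}
For holomorphic $\Phi,\Psi$ without common zeros, put
\begin{equation}\label{model}
f=\bar\Phi\,(|\Phi|^a+|\Psi|^b)^{-2/a},\quad g=\bar\Psi\,(|\Phi|^a+|\Psi|^b)^{-2/b},\quad W=\Phi\Psi'-\tfrac ab\Phi'\Psi .
\end{equation}
Differentiation gives
\begin{equation}\label{W}
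Df=-\frac{2b}a\overline W|g|^{b-2}\bar g,\qquad Dg=2\overline W|f|^{a-2}\bar f .
\end{equation}
The pair $(\Phi,\Psi)=(1,z)$ gives a solution $(f_0,g_0)$ of \eqref{S2} with $\rho=(1+|z|^b)^{-1}$ and $E=E_0$.

Let $\mathcal P$ be the set of linearly independent pairs of polynomials of degree at most one, with $\Phi$ constant if $a>b$. As $(\Phi,\Psi)$ runs over $\mathcal P$, the function $f$ (if $p>4/3$) or $g$ (if $p\leq4/3$) runs over $E_p\setminus\{0\}$. All these functions arise from $f_0$ or $g_0$ by symmetries of the quotient $\|Du\|_p/\|u\|_q$. These symmetries are constant multiples, translations, dilations and, for $p=4/3$, the maps $u\mapsto\Phi^{-1}u(\Psi/\Phi)$ with $(\Phi,\Psi)\in\mathcal P$. So the quotient equals $C_p$ on $E_p\setminus\{0\}$.

Let $N=3$ and $Y_j=\langle e_j\psi,\chi\rangle$. From \eqref{S3}, $\dv Y=3(A^3-B^3)$. Therefore $\int A^3=\int B^3$ and
\begin{equation}\label{Q3}
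\frac{\|D\psi\|_{3/2}}{\|\psi\|_3}=\frac{\|D\chi\|_{3/2}}{\|\chi\|_3}=\Big(18\pi\frac E{E_0}\Big)^{1/3},\qquad E_0=\frac{4\pi}3 .
\end{equation}
For $|\eta|=1$, the pair $(\eta,x\eta)/(1+|x|^3)$ solves \eqref{S3} and has $E=E_0$. The Kelvin transform $\psi\mapsto|x|^{-3}x\,\psi(x/|x|^2)$ preserves both norms. Together with translations and dilations, it shows that all nonzero functions in \eqref{opt} have quotient $(18\pi)^{1/3}$.

\subsection{Reduction of Theorem \ref{T4} and proof of Theorem \ref{T5}}

For a planar field $\bU$, the function $u=U_2+iU_1$ satisfies $Du=\curl\bU+i\dv\bU$. So $\bU$ is divergence-free exactly when $Du$ is real. By \eqref{W}, $Dg$ can be real only if $\overline W\Phi$ is real, which forces $\Phi$ to be constant. Hence, for $p\leq4/3$, the divergence-free elements of $E_p$ are those of $E_p^{\rm sol}$. Theorem \ref{T1} thus gives the best constant and the optimizers in Theorem \ref{T4}. The remainder term is obtained in Section 3.

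\begin{proof}[Proof of Theorem \ref{T5}]
Apply Theorem \ref{T3} to the exterior algebra of $\R^3$, with $e_j=dx_j\wedge\,-\,\iota_{\partial_j}$. For a one-form $\bU$ we have $D\bU=d\bU-\dv\bU$, which gives \eqref{DC}. The radial fields in the statement belong to the second family in \eqref{opt}, so they give equality. Conversely, if $\bU\ne0$ is a curl-free optimizer, its dual function $\chi$ is scalar valued. It is also an optimizer by \eqref{Q3}, so it belongs to the first family in \eqref{opt}. Then $\dv\bU=3\alpha(1+\lambda|x-x_0|^3)^{-2}$, and this determines $\bU$.
\end{proof}

\section{The planar inequality and its stability---Proofs of Theorem \ref{T1}, Theorem \ref{T2} and Theorem \ref{T4}}

Let $(f,g)$ be a nonzero solution of \eqref{S2}. On $\Omega$ put
\[
\tau=\log\frac{B^b}{A^a},\qquad\zeta=\frac{B^b}\rho=\frac{e^\tau}{1+e^\tau},\qquad G=\frac{A^2B^2}\rho=(1-\zeta)^{2/a}\zeta^{2/b}.
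\]
We regard $\zeta$ and $G$ as functions of $\tau$. The beta integral gives $\int_\R G\,d\tau=m$. Let $H(\tau)=m^{-1}\int_{-\infty}^\tau G$. Comparing the behavior at $\tau=\pm\infty$, we see that $|H-\zeta|\leq CG$.

Define the vector fields $Y=b\overline{fg}$ and $V=Y/G$. The formula for $D(fg)$ gives
\begin{equation}\label{Y}
G|V|^2=b^2\rho,\qquad\curl Y=0,\qquad\dv Y=G'|V|^2 .
\end{equation}
The system reads $Df/f=-\frac2a\zeta V$, $Dg/g=\frac2b(1-\zeta)V$. The fields
\[
X_f=\frac{Df}f-\nabla\log A=i\nabla\arg f,\qquad X_g=\frac{Dg}g-\nabla\log B=i\nabla\arg g
\]
are divergence-free on $\Omega$, and
\begin{equation}\label{XX}
bX_g-aX_f=2V-\nabla\tau .
\end{equation}
Finally, let $\Phi=\bar f\rho^{-2/a}$ and $\Psi=\bar g\rho^{-2/b}$. These functions are $C^1$ on $O$, they satisfy $|\Phi|^a+|\Psi|^b=1/\rho$, and $(f,g)$ is recovered from them by \eqref{model}. On $\Omega$ we have $\Phi=(1-\zeta)^{2/a}/f$ and $\Psi=\zeta^{2/b}/g$, so
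\begin{equation}\label{hol}
\frac{D\Phi}\Phi=-\frac2a\zeta(\nabla\tau-V),\qquad\frac{D\Psi}\Psi=\frac2b(1-\zeta)(\nabla\tau-V).
\end{equation}

\begin{lemma}\label{L5}
We have $\displaystyle\int_\Omega G|\nabla\tau-V|^2\leq b^2(E-E_0)$.
\end{lemma}

\begin{proof}
Let
\[
X=a(1-H)X_f+bHX_g=-a\frac{1-H}{A^2}\cJ_f-b\frac H{B^2}\cJ_g .
\]
Near $\zeta=0$, $H$ is the product of $\zeta^{2/b}=B^2\rho^{-2/b}$ and a smooth function of $\zeta$. The analogous statement holds for $1-H$ near $\zeta=1$. Thus both coefficients on the right are $C^1$ on $O$. By \eqref{Boch}, $X$ and its distributional divergence are continuous on $O$. On $\Omega$, \eqref{Y} and \eqref{XX} give
\begin{equation}\label{divX}
m\dv X=G\,\nabla\tau\cdot(2V-\nabla\tau)=b^2\rho-G|\nabla\tau-V|^2 .
\end{equation}
It therefore suffices to show that $\int_O\dv X\geq2\pi b$.

Write $X=Z-\nabla\Lambda$, where
\[
Z=2(H-\zeta)V,\qquad\Lambda=\log\rho+\int_{-\infty}^\tau(H-\zeta).
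\]
Then $|Z|^2\leq C\rho$, the function $\Lambda$ is locally Lipschitz on $O$, and $\Lambda-\log\rho$ is bounded. The functions $\eta_n=\min\{1,(1+\Lambda/n)_+\}$ have compact support in $O$ and increase to $1$. With $d_n=n^{-1}\int_{\{-n<\Lambda<0\}}|\nabla\Lambda|^2$, we get
\[
\int\eta_n\dv X\geq d_n-\|Z\|_2\sqrt{d_n/n}.
\]
Fix $n_0>0$ with $|\{\Lambda\geq-n_0\}|>0$. Since symmetrization decreases the capacity of a condenser,
\[
nd_n\geq\frac{4\pi(n-n_0)^2}{\log\big(|\{\Lambda>-n\}|/|\{\Lambda\geq-n_0\}|\big)} .
\]
By Lemma \ref{L2}, $|\{\Lambda>-n\}|\leq C_\gamma e^{\gamma n}$ for every $\gamma>2/b$. Hence $\liminf d_n\geq2\pi b$. We conclude by monotone convergence, applied to the two terms in \eqref{divX}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
The inequality follows from Lemma \ref{L1}, \eqref{Q2} and Lemma \ref{L5}, and we have seen that equality holds on $E_p$.

Suppose now that $E=E_0$. Then $\nabla\tau=V$ on $\Omega$, which is dense in $O$. By \eqref{hol} and \eqref{W}, $\Phi$ and $\Psi$ are holomorphic on $O$ and $W=1$. The function $v=-\log\rho=\log(|\Phi|^a+|\Psi|^b)$ is $C^2$ on $O$, is bounded below, and has compact sublevel sets. On $\Omega$ we have $\Delta v=\zeta(1-\zeta)|V|^2$.

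The function $k=(\zeta-H)/G$ and its derivative are bounded, and
\[
\dv(kY)=(kG)'|V|^2=\big(\zeta(1-\zeta)-G/m\big)|V|^2 .
\]
So Lemma \ref{L3} gives $\int_O\Delta v=b^2E_0/m=2\pi b$.

Let $O_1$ be a component of $O$. We claim that a holomorphic $F\not\equiv0$ on $O_1$ with $|F|^a\leq Ce^v$ has at most $b/a$ zeros, counted with multiplicity. For $\ep>0$, the subharmonic function $\max\{a\log|F|,(1+\ep)v-n\}$ equals $(1+\ep)v-n$ outside a compact set. Its Riesz mass is therefore at most $2\pi b(1+\ep)$. For large $n$ it equals $a\log|F|$ near small circles around any given finite set of zeros, and each zero then contributes $2\pi a$ times its multiplicity. This proves the claim.

If $a>b$, the claim applied to $\Phi-\Phi(z_0)$ shows that $\Phi$ is constant. Then $W=1$ shows that $\Psi$ is affine. If $a=b$, some nontrivial linear combination of $1,\Phi,\Psi$ has a double zero, and so it vanishes identically. Thus $(\Phi,\Psi)=P_0+\varphi P_1$ with $P_0,P_1\in\C^2$ and $\varphi$ holomorphic. Now $1=W=\det(P_0,P_1)\varphi'$ shows that $\varphi$ is affine. In both cases $v$ is bounded on bounded subsets of $O_1$. Hence $O_1=\C$ and $(\Phi,\Psi)\in\mathcal P$.
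\end{proof}

The same structure gives the nondegeneracy of the optimizers.

\begin{lemma}\label{L6}
Every solution $(\dot f,\dot g)\in L^a\times L^b$ of the linearization of \eqref{S2} at $(f_0,g_0)$ is the derivative of \eqref{model} along a curve in $\mathcal P$ through $(1,z)$.
\end{lemma}

\begin{proof}
Let $r=|z|$. Since $(a-2)(b-2)=4$, we have
\[
|D\dot f|\leq C(1+r)^{2-b}|\dot g|,\qquad|D\dot g|\leq C(1+r)^{-4}|\dot f| .
\]
By elliptic regularity, $\dot f$ and $\dot g$ are bounded and $C^1$, and they are smooth away from the origin. Applying $\cT$, we find that $\dot g=O(r^{-1})$ and $\dot f=O(r^{2-b}+r^{-1}\log r)$ at infinity.

For any local solution of \eqref{S2} with $fg\neq0$, \eqref{XX} gives $\Delta\tau=2\dv V$. Together with \eqref{Y}, this yields
\[
\dv(G\nabla\tau-Y)=G'|\nabla\tau-V|^2 .
\]
We linearize this identity at $(f_0,g_0)$, where $\nabla\tau=V$, and denote variations by dots. The field $\dot Y$ is curl-free on $\C$ and tends to zero, so $\dot Y=\nabla\varphi$ with $\varphi=o(r)$. It follows that $G\dot\tau-\varphi$ is harmonic on $\C\setminus\{0\}$. Here $G=r^2/(1+r^b)$ and $|G\dot\tau|\leq C(|\dot f|+r|\dot g|)\leq C$. Thus the singularity is removable and $G\dot\tau-\varphi$ is constant. This says that the variation of $\nabla\tau-V$ vanishes.

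By \eqref{hol}, $\dot\Phi$ and $\dot\Psi$ are then entire. The formulas
\[
\dot\Phi=-\frac{\dot f}{f_0}-\frac2a\zeta\dot\tau,\qquad\dot\Psi=z\Big(-\frac{\dot g}{g_0}+\frac2b(1-\zeta)\dot\tau\Big)
\]
give $\dot\Phi=O(1+r^{b-3}\log r)$ and $\dot\Psi=O(r)$. So both are affine, and $\dot\Phi$ is constant if $b<4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
As in \cite{BE}, we combine compactness and nondegeneracy. Let $\delta(F)=\|F\|_p^2-C_p^2\|\cT F\|_q^2\geq0$. If the theorem fails, there are $F_n$ with $\|F_n\|_p=1$ and $\delta(F_n)=o(d_n^2)$, where $d_n=\operatorname{dist}(F_n,DE_p)\in(0,1]$. By Lemma \ref{L1}, Theorem \ref{T1} and the symmetries, we may renormalize so that $F_n\to F_0=Du_0$, where $u_0$ is $f_0$ or $g_0$.

The parametrization of $DE_p\setminus\{0\}$ by $\mathcal P$ is $C^1$ with values in $L^p$. Let $\mathcal N$ be the range of its differential at $(1,z)$, and let $\mathcal N_1$ be a closed complement of $\mathcal N$. By the inverse function theorem,
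\[
F_n=F_n^*+\ep_n\varphi_n,\qquad F_n^*\in DE_p,\quad\varphi_n\in\mathcal N_1,\quad\|\varphi_n\|_p=1,\quad d_n\leq\ep_n\to0 .
\]

Let $j_r(F)=\|F\|_r^{2-r}|F|^{r-2}F$ and $\mathcal F=j_{p'}\circ C_p^2\cT^*\circ j_q\circ\cT$. Since $p',q>2$, the map $\mathcal F$ is $C^1$ near $F_0$. Its derivative at $F_0$ is compact, because $\varphi\mapsto|u_0|^{q-2}\cT\varphi$ is compact from $L^p$ to $L^{q'}$ by Rellich's theorem. We have $\delta'(F)=2\big(j_p(F)-j_p(\mathcal F(F))\big)$, so $\mathcal F(F_n^*)=F_n^*$.

Ekeland's principle gives $\tilde F_n$ such that $\|\tilde F_n-F_n\|_p$ and $\|\delta'(\tilde F_n)\|_{p'}$ are at most $\delta(F_n)^{1/2}=o(\ep_n)$. As $j_{p'}=j_p^{-1}$ is locally Lipschitz, $F_n=\mathcal F(F_n)+o(\ep_n)$. Subtracting the equation for $F_n^*$, we obtain $\varphi_n-\mathcal F'(F_0)\varphi_n\to0$. Hence a subsequence converges to a unit vector $\varphi\in\mathcal N_1$ with $\varphi=\mathcal F'(F_0)\varphi$.

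Subtract from $\varphi$ a multiple of $F_0\in\mathcal N$ so that $\|F\|_p$ is stationary in the resulting direction. Then $\|\cT F\|_q$ is stationary too, since $\delta'(F_0)=0$, and so is $\|\mathcal F(F)\|_p$. The fixed point equation therefore becomes the linearization of \eqref{S2}. By Lemma \ref{L6}, $\varphi\in\mathcal N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Repeat the last proof for real $F_n$, with $E_p^{\rm sol}$ in place of $E_p$ and with the complement taken in the real $L^p$ space. We obtain a real $\varphi\in\mathcal N$, and it suffices to show that $\varphi$ is tangent to $\curl E_p^{\rm sol}$. By \eqref{W}, $\operatorname{Im}(\dot\Phi-\dot W)=0$. Since $\dot W$ is constant, so is $\dot\Phi$. Hence $\cT\varphi$ is tangent to the family $\alpha\overline{(z-z_0)}(1+\lambda|z-z_0|^q)^{-2/q}$, $\alpha\in\C$. The variation of $\alpha$ is real because $\varphi$ is real, as required.
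\end{proof}

\section{The inequality for the Dirac operator---Proof of Theorem \ref{T3}}

\subsection{Pointwise identities}

Let $(\psi,\chi)$ be a nonzero solution of \eqref{S3}. On $\Omega$ put
\[
\sigma=\log\frac BA,\quad\kappa=\frac\rho{AB},\quad\zeta=\frac{B^3}\rho,\quad T=2\zeta-1,\quad y=\frac Y{AB},\quad\ep=1-|y|^2,\quad d=\frac{\nabla\sigma}\kappa-y .
\]
For the model solution, $\sigma=\log|x|$, $\kappa=1/|x|$ and $y=x/|x|$, so that $\ep=0$ and $d=0$.

Let $\hat\psi=\psi/A$, $\hat\chi=\chi/B$, $r=\hat\chi-y\hat\psi$ and $\tilde r=\hat\psi+y\hat\chi$. The vectors $e_j\hat\psi$ are orthonormal, and so are the $e_j\hat\chi$. Hence $r\perp e_j\hat\psi$, $\tilde r\perp e_j\hat\chi$ and $|r|^2=|\tilde r|^2=\ep\in[0,1]$. With
\[
X=-\tfrac12(3\zeta\kappa y+\nabla\log A),\qquad\tilde X=\tfrac12\big(3(1-\zeta)\kappa y-\nabla\log B\big),
\]
the system becomes
\begin{equation}\label{hat}
D\hat\psi=2X\hat\psi-3\zeta\kappa r,\qquad D\hat\chi=2\tilde X\hat\chi-3(1-\zeta)\kappa\tilde r .
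\end{equation}
We also have $\cJ_\psi=-2A^2X$, $\cJ_\chi=-2B^2\tilde X$ and
\begin{equation}\label{sum}
\tilde X-X=\kappa\big(y-\tfrac12d\big),\qquad\tilde X+X+\nabla\log\kappa=\tfrac32T\kappa d .
\end{equation}
Define $K_j,\tilde K_j\in\mathbb V$ by
\begin{equation}\label{K}
\begin{split}
\partial_j\hat\psi&=-X_j\hat\psi-e_jX\hat\psi+\zeta\kappa e_jr+\kappa K_j,\\
\partial_j\hat\chi&=-\tilde X_j\hat\chi-e_j\tilde X\hat\chi+(1-\zeta)\kappa e_j\tilde r+\kappa\tilde K_j ,
\end{split}
\end{equation}
and write $|K|^2=\sum_j|K_j|^2$.

\begin{lemma}\label{L7}
On $\Omega$ we have
\begin{gather}
\dv X=|X|^2+\kappa^2\big(3\zeta^2\ep-\tfrac12|K|^2\big),\quad
\dv\tilde X=|\tilde X|^2+\kappa^2\big(3(1-\zeta)^2\ep-\tfrac12|\tilde K|^2\big),\label{dX}\\
y\cdot\nabla\ep=2\kappa(T|y|^2\ep+\xi),\qquad\text{where }|\xi|\leq\sqrt\ep\,(|K|+|\tilde K|).\label{dep}
\end{gather}
\end{lemma}

\begin{proof}
From $|\hat\psi|=1$ and \eqref{hat} we get $\langle K_j,\hat\psi\rangle=0$ and $\sum e_jK_j=0$. Therefore $(X_j\hat\psi+e_jX\hat\psi)_j$, $(e_jr)_j$ and $(K_j)_j$ are mutually orthogonal in $\mathbb V^3$. It follows that
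\[
|\nabla\hat\psi|^2=2|X|^2+\kappa^2(3\zeta^2\ep+|K|^2),\qquad|D\hat\psi|^2=4|X|^2+9\zeta^2\kappa^2\ep .
\]
Since $\cJ_{\hat\psi}=-2X$, \eqref{Boch} gives the first formula in \eqref{dX}. The second is proved in the same way.

Next, $\tilde r=\ep\hat\psi+yr$ and $r=\ep\hat\chi-y\tilde r$. Differentiating $y_i=\langle e_i\hat\psi,\hat\chi\rangle$, we find
\[
\tfrac12\partial_j\ep=\langle\partial_j\hat\psi,\tilde r\rangle+\langle\partial_j\hat\chi,r\rangle=\langle\partial_j\hat\psi,yr\rangle-\langle\partial_j\hat\chi,y\tilde r\rangle .
\]
Multiply by $y_j$, sum over $j$, and insert \eqref{K}. The terms with $X$ and $\tilde X$ drop out, because $r\perp e_j\hat\psi$ and $\tilde r\perp e_j\hat\chi$. This leaves \eqref{dep} with $\xi=\sum_jy_j(\langle K_j,yr\rangle-\langle\tilde K_j,y\tilde r\rangle)$.
\end{proof}

\subsection{Three integral identities}

We use the following functions of $\sigma$, and primes now denote $d/d\sigma$. With $t=e^{-|\sigma|}\in(0,1]$ and $s=1-t$, let
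\begin{gather*}
h=\frac{B^2}{A^2+B^2},\qquad G=\zeta(1-\zeta),\qquad R=\frac{\rho^2}{(A^2+B^2)^3}=\frac{(1+t^3)^2}{(1+t^2)^3}\in\Big[\frac12,1\Big],\\
\beta=\frac{(\zeta-h)^2}{h(1-h)}=\frac{t^2s^2}{(1+t^3)^2}\leq\frac1{16},\qquad k=\frac{\operatorname{sgn}\sigma}8\,t^2s(1+2s).
\end{gather*}
We have $G'=-3TG$, $GR=(2\cosh\sigma)^{-3}$, $\int_\R G=\frac13$ and $\int_\R GR=\frac\pi{16}$. Put
\[
c=\frac{3\pi}{16}=0.5890\ldots,\qquad L=\frac1G\int_{-\infty}^\sigma G\,(c-R).
\]
Then $L$ is odd and
\begin{equation}\label{ode}
L'=3TL+c-R .
\end{equation}
As $t\to0$, we have $|L|=\frac{1-c}3+O(t^2)$ and $L'=O(t^2)$. So $L$ is a locally Lipschitz function of $(A,B)\neq0$. Finally, let
\[
w=\Big(\frac{\rho}{A^2+B^2}\Big)^{1/2},\qquad I=\int w^6=\int\rho R,
\]
with $w=0$ outside $O$. By Lemma \ref{L4}, $\nabla w\in L^2(\R^3)$. For the model solution, $w=(1+|x|^2)^{-1/2}$ and $I$ equals $I_0:=\pi^2/4=cE_0$.

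\begin{lemma}\label{L8}
We have
\begin{align}
3I-\int|\nabla w|^2&=\int_\Omega\rho R\Big[\frac34(1-3\beta)|d|^2-3\beta\ep+\frac{|K|^2}{2h}+\frac{|\tilde K|^2}{2(1-h)}\Big],\label{I1}\\
cE-I&=\int_\Omega\rho\Big[L'\ep+\Big(L'-\frac32TL\Big)|d|^2+L\big(|\tilde K|^2-|K|^2\big)\Big],\label{I2}\\
0&=\int_\Omega\rho\Big[\big(kT(3-2|y|^2)-k'|y|^2\big)\ep-k'\ep\,y\cdot d-2k\xi\Big].\label{I3}
\end{align}
\end{lemma}

\begin{proof}
Let $\bar X=(1-h)X+h\tilde X$. We have $\nabla h=2h(1-h)\kappa(y+d)$ and $(1-h)\zeta^2+h(1-\zeta)^2=h(1-h)(1+\beta)$. So \eqref{sum} and \eqref{dX} give
\[
\dv\bar X=|\bar X|^2+h(1-h)\kappa^2\Big[3-\frac34|d|^2+3\beta\ep-\frac{|K|^2}{2h}-\frac{|\tilde K|^2}{2(1-h)}\Big].
\]
Moreover,
\[
\nabla\log w=\tfrac12\nabla\log A+\big(\tfrac32\zeta-h\big)\nabla\sigma,\qquad\bar X=\tfrac12\big(3(h-\zeta)\kappa y-\nabla\log A-h\nabla\sigma\big),
\]
so that $\nabla\log w+\bar X=\frac32(\zeta-h)\kappa d$. Now insert these formulas, and $w^2h(1-h)\kappa^2=\rho R$, in
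\[
\dv(w^2\bar X)=|\nabla w+w\bar X|^2-|\nabla w|^2+w^2(\dv\bar X-|\bar X|^2).
\]
Since $w^2\bar X=-\frac12\rho(A^2+B^2)^{-2}(\cJ_\psi+\cJ_\chi)$, Lemma \ref{L4} yields \eqref{I1}.

Next, let $\mathcal Z=\kappa GL(\tilde X-X)=\frac L{2\rho}(B^2\cJ_\psi-A^2\cJ_\chi)$. From \eqref{sum}, \eqref{dX} and $\kappa^3G=\rho$ we obtain
\begin{align*}
\rho^{-1}\dv\mathcal Z&=(L'-3TL)(y+d)\cdot\big(y-\tfrac12d\big)+\tfrac32TL\,d\cdot\big(y-\tfrac12d\big)\\
&\quad-3TL\ep-\tfrac12L\big(|\tilde K|^2-|K|^2\big).
\end{align*}
Since $\dv Y=-3T\rho$, we also have $\rho^{-1}\dv(LY)=L'(y+d)\cdot y-3TL$. In $\dv(2\mathcal Z-LY)$ the terms with $y\cdot d$ cancel. Integrating with Lemmas \ref{L3} and \ref{L4} and using \eqref{ode}, we get \eqref{I2}.

By \eqref{dep}, the integrand in \eqref{I3} is $-\dv(k\ep Y)$, and Lemma \ref{L3} applies.
\end{proof}

The term $-3\beta\ep$ in \eqref{I1} has the wrong sign. It will be absorbed by \eqref{I2} where $A$ and $B$ are comparable, and with the help of \eqref{I3} elsewhere.

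\subsection{Positivity}

\begin{lemma}\label{L9}
For $\sigma\geq0$ we have
\[
R\geq\frac1{1+3t^2},\qquad0\leq L\leq\frac R7,\qquad L'\geq\Big(c-\frac12\Big)t^3+\Big(1+\frac t4\Big)\frac{t^2s^2}{(1+t^2)^3}.
\]
\end{lemma}

\begin{proof}
The first bound follows from $(1+t^3)^2(1+3t^2)-(1+t^2)^3=t^3(2-3t+6t^2+3t^5)$. Next,
\[
2(1+t^2)^4-(1+t^3)^2(2+5t^2)=t^2(3-4t+2t^2)+10t^4s+3t^6(2-t^2)\geq0 .
\]
Therefore
\[
\Big(\frac{GR}7-GL\Big)'=G\Big(\frac{R\,(4+10t^2)}{7(1+t^2)}-c\Big)\leq G\Big(\frac47-c\Big)<0 .
\]
As $GR/7-GL\to0$ at $+\infty$, we get $L\leq R/7$.

To bound $L'$, regard $R$ as a function of $T=\frac{1-t^3}{1+t^3}\in(0,1)$. The derivative
\[
\frac{dR}{dT}=R\,\frac{s(1+t^3)}{t(1+t^2)}=R\,(2\sinh\sigma-\tanh\sigma)
\]
is positive and increasing. So $\nu(T)=T\frac{dR}{dT}-R+c$ is increasing. By \eqref{ode}, $(GL'/T)'=-G\nu T'/T^2$. Since $4G=1-T^2$, integration gives
\[
L'=\frac T{1-T^2}\int_T^1\frac{1-\theta^2}{\theta^2}\nu(\theta)\,d\theta\geq\frac{1-T}{1+T}\,\nu(T)=t^3\nu(T).
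\]
Using $R-\frac12=\frac{s^2(1+2t+2t^3+t^4)}{2(1+t^2)^3}$, we write $t^3\nu=(c-\frac12)t^3+\frac{t^2s^2}{(1+t^2)^3}\,\ell$, where
\[
\ell=\frac{(1+t^3)^2(1+t+t^2)}{1+t^2}-\frac t2(1+2t+2t^3+t^4).
\]
The bound for $L'$ now follows from
\[
4(1+t^2)\Big(\ell-1-\frac t4\Big)=t(1-4t+5t^2)+6t^5+2t^7+4t^8\geq0 .
\]
In particular $L'>0$, and so $L\geq0$.
\end{proof}

Let $\rho\,\mathcal Q_\mu$ be the sum of the integrand of \eqref{I1}, $\mu$ times that of \eqref{I2}, and that of \eqref{I3}.

\begin{lemma}\label{L10}
If $1.96\leq\mu\leq2.2$, then $\mathcal Q_\mu\geq0$ on $\Omega$. Equality holds only where $\ep=0$, $d=0$ and $K=\tilde K=0$.
\end{lemma}

\begin{proof}
Exchanging $\psi$ and $\chi$ leaves $\mathcal Q_\mu$ unchanged, so we assume that $\sigma\geq0$. By \eqref{ode}, $L'-\frac32TL=\frac12(L'+c-R)$. By Lemma \ref{L9}, the coefficients of $|d|^2$, $|K|^2$ and $|\tilde K|^2$ are thus at least
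\[
\frac{39}{64}R-1.1(R-c)_+\geq\frac18,\qquad R\Big(\frac{1+t^2}2-\frac{2.2}7\Big)\geq\frac{R(1+3t^2)}6\geq\frac16,\qquad R\geq\frac12,
\]
respectively. Since $\ep|y|^2\leq\frac14$, we also have
\[
|k'\ep\,y\cdot d|\leq\tfrac18|d|^2+\tfrac12k'^2\ep,\qquad2|k\xi|\leq\tfrac16|K|^2+\tfrac12|\tilde K|^2+8k^2\ep .
\]
Hence $\mathcal Q_\mu\geq(q_1+q_2-q_3)\ep$, where
\[
q_1=\mu L'-3R\beta,\qquad q_2=kT(3-2|y|^2)-k'|y|^2,\qquad q_3=8k^2+\tfrac12k'^2 .
\]
It suffices to prove that $q_1+q_2>q_3$. Indeed, $\mathcal Q_\mu=0$ then forces $\ep=0$, so $\xi=0$, and the remaining terms are positive multiples of $|d|^2$, $|K|^2$ and $|\tilde K|^2$.

\textbf{Estimate of $q_1$.} We first check that
\[
1.04-0.49t\leq\big(\tfrac98-t\big)(1+t^2)^3 .
\]
For $t\leq\frac18$ the left side is at most $\frac98-t$. For $t\geq\frac18$ we have $t(\frac98-t)\geq\frac18$, so the right side is at least $\frac98-t+\frac38(t+t^3)$. This exceeds the left side by $0.085-0.135t+0.375t^3$, which is positive both for $t\leq0.6$ and for $t\geq0.6$. Since $R\beta=t^2s^2(1+t^2)^{-3}$, Lemma \ref{L9} now gives
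\[
q_1\geq0.174\,t^3-\frac{t^2s^2(1.04-0.49t)}{(1+t^2)^3}\geq0.174\,t^3-\frac{t^2}8s^2(1+8s).
\]

\textbf{Estimate of $q_2$.} We have $-k'=t^2P/8$ with $P=6-15t+8t^2=8s^2-s-1$, and $T\geq s(1+\frac t2)$. We claim that
\[
q_2\geq\frac{t^2}8\big(s^2(1+2s)+P\big).
\]
As $q_2$ is affine in $|y|^2$, it is enough to check the endpoints. For $|y|=1$ use $T\geq s$. For $y=0$ use $T\geq s(1+\frac t2)$ and $P-2s^2(1+2s)=t(1-6t+4t^2)\leq ts^2$.

\textbf{Estimate of $q_3$.} We have $t(1+2s)^2=1+3s-4s^3\leq2$. The critical points of $tP$ are $t=\frac14$ and $t=1$, so $|tP|\leq1$. Also $-\frac{33}{32}\leq P\leq6s^2$. Hence
\[
q_3=\frac{t^3}8\Big(ts^2(1+2s)^2+\frac{tP^2}{16}\Big)\leq\frac{t^3}8\big(2.375\,s^2+0.065\big).
\]

Since $s^2(1+2s)+P-s^2(1+8s)=t(6s^2-2s-1)$, the three estimates give
\[
q_1+q_2-q_3\geq\frac{t^3}8\big(3.625\,s^2-2s+0.327\big)>0,
\]
because the last quadratic has negative discriminant.
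\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Optimizers exist by Lemma \ref{L1}. Let $(\psi,\chi)$ be the solution of \eqref{S3} associated with any nonzero one. By \eqref{Q3}, $E\leq E_0$. Write $I=I_0\theta^3$. The sharp $L^2$ Sobolev inequality on $\R^3$ \cite{Aub,Tal} states that
\[
\int|\nabla w|^2\geq3\Big(\frac{\pi^2}4\Big)^{2/3}I^{1/3}=3I_0\theta .
\]
From \eqref{I1} and $\beta\leq\frac1{16}$ we get $\theta^2\geq\frac{16}{17}$. From $I\leq E\leq E_0$ we get $\theta^3\leq1/c$. Thus $0.97<\theta<1.2$, and
\[
\mu:=3-\frac3{1+\theta+\theta^2}\in[1.96,2.2].
\]
This choice gives $\mu(\theta^3-1)=3(\theta^3-\theta)$. By Lemmas \ref{L8} and \ref{L10},
\[
0\leq\int_\Omega\rho\,\mathcal Q_\mu\leq3I_0(\theta^3-\theta)+\mu(cE-I_0\theta^3)=\mu c\,(E-E_0)\leq0 .
\]
Hence $E=E_0$, which proves the inequality.

It remains to identify $\psi$. By Lemma \ref{L10}, the quantities $\ep$, $d$, $K$ and $\tilde K$ vanish on $\Omega$. Since $\kappa y=\nabla\sigma$, we have $X=\nabla\log(A/\sqrt\rho)$. So \eqref{K} says that $\phi=\psi/\sqrt\rho$ satisfies
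\[
\partial_j\phi=e_j\eta,\qquad\eta=-X\phi=-\tfrac13D\phi .
\]
By continuity, $\partial_j\phi=e_j\eta$ holds on all of $O$ with $\eta=-\frac13D\phi$. The symmetry of second derivatives gives $e_i\partial_i\eta=-e_j\partial_j\eta$ in distributions for $i\neq j$. As there are three indices, $\eta$ is locally constant.

Fix a component $O_1$ of $O$. If $\eta=0$ there, then $\phi$ is constant. Otherwise $\phi=|X|^{-2}X\eta$ at any point of $O_1\cap\Omega$, and so $\phi=(x-x_0)\eta$ on $O_1$ for some $x_0$. The same alternative holds for $\tilde\phi=\chi/\sqrt\rho$. Now $\rho^{-1/2}=|\phi|^3+|\tilde\phi|^3$ is bounded on bounded subsets of $O_1$. Therefore $O_1=\R^3$ and
\[
\psi=\frac\phi{|\phi|^3+|\tilde\phi|^3}.
\]
The functions $\phi$ and $\tilde\phi$ have no common zero, and they are not both constant because $\rho\in L^1$. The remaining three cases are those listed in \eqref{opt}.
\end{proof}

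\end{document}
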